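# Unconditional blow-up above the critical threshold for homogeneous aggregation–diffusion gradient flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calvez and Gallouët proved that every solution of a one-dimensional particle approximation of the critical Keller–Segel equation blows up in the supercritical regime, except possibly for finitely many values of the coupling. We remove these exceptions. We then prove the corresponding theorem for the partial differential equation itself, in every dimension and for every Riesz kernel, with no assumption on symmetry or on the sign of the energy. The lifespan is bounded in terms of the mass and the second moment alone. For the Newtonian kernel this answers a question of Blanchet, Carrillo and Laurençot.

## 1. Introduction

### The two models

**Particles.** Let $N\ge2$, $m=1+\lambda>1$ and $\chi>0$. On $\mathcal R^N=\{X_1<\dots<X_N,\ \sum X_i=0\}$ consider

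$$\dot X=-\nabla F_N(X),\qquad F_N(X)=\frac1\lambda\sum_{k=1}^{N-1}(X_{k+1}-X_k)^{-\lambda}-\frac\chi\lambda\sum_{i\ne j}|X_i-X_j|^{-\lambda}.\tag{1.1}$$

The critical coupling $C_N$ is defined by

$$\frac1{C_N}=\sup_{X\in\mathcal R^N}\frac{\sum_{i\neq j}|X_i-X_j|^{-\lambda}}{\sum_k(X_{k+1}-X_k)^{-\lambda}}.\tag{1.2}$$

**The equation.** Let $d\ge1$, $0<\lambda<d$, $q=\lambda/d$, $m=1+q$ and $K(x)=|x|^{-\lambda}/\lambda$. Consider

$$\partial_t\rho=\Delta\rho^m-\operatorname{div}(\rho\,\nabla K*\rho)\quad\text{in }\mathbb R^d.\tag{1.3}$$

A coupling constant in front of $K$ can be absorbed by rescaling $\rho$ and $t$. The free energy, velocity, dissipation and second moment are

$$F(\rho)=\frac1q\int\rho^m-\frac12\int\rho\,K*\rho,\qquad v=-\frac{\nabla\rho^m}{\rho}+\nabla K*\rho,$$

$$D(\rho)=\int\rho|v|^2,\qquad I(\rho)=\int|x|^2\rho .$$

Let $C_*$ be the best constant in the Hardy–Littlewood–Sobolev type inequality

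$$\iint\frac{g(x)g(y)}{|x-y|^{\lambda}}\,dx\,dy\le C_*\|g\|_1^{2-m}\|g\|_m^m .$$

The critical mass is $M_c=(2d/C_*)^{1/(2-m)}$. Densities of mass $M$ and negative energy exist exactly when $M>M_c$.

We call a density $\rho\ge0$ *admissible* if $\rho\in L^1\cap L^\infty$, $\rho^m\in H^1$, and $I(\rho)$ and $D(\rho)$ are finite. When $\lambda\ge d-1$, the field $\nabla K$ is not locally integrable, and we also require $\rho\in H^1$ so that the force $\nabla(K*\rho)$ is a function.

A *solution on $[0,T)$* is a nonnegative distributional solution $\rho\in C([0,T);L^1)$ of (1.3), with $I(\rho_0)<\infty$, such that for every $T'<T$

$$\rho\in L^\infty((0,T')\times\mathbb R^d),\qquad \rho^m\in L^2(0,T';H^1),\qquad\int_0^{T'}D(\rho(t))\,dt<\infty .$$

When $\lambda\ge d-1$ we also require $\rho\in L^2(0,T';H^1)$. The free energy solutions of [BCL] belong to this class.

### Previous results

In both models, negative energy forces blow-up by the virial identity. The question is what happens for nonnegative energy.

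* For (1.1), Calvez and Gallouët [CG, Theorems 1.3 and 1.4] proved global existence when $\chi<C_N$. They proved finite-time blow-up of all solutions when $\chi>C_N$ and $\chi\notin\{C_p:p<N\}$. Their proof is by compactness, and they note that it does not readily extend to (1.3).
* For (1.3) with the Newtonian kernel ($d\geq3$, $\lambda=d-2$), Blanchet, Carrillo and Laurençot [BCL] proved global existence for $M\le M_c$ and blow-up for negative energy. They left open whether global solutions with $M>M_c$ exist.
* For the same kernel, Bedrossian and Kim [BK] proved blow-up for continuous *radial* data with $\rho_0(0)>0$ and $M>M_c$, by mass comparison (see also [Y]).

The nonradial Newtonian problem is listed as open in [CCY, §2.2], and the one-dimensional problem is discussed in [CCH1]. To my knowledge both have remained open.

### New results

**Theorem 1.** *For every $\chi>C_N$, every solution of (1.1) blows up at a time $T\le C(N,m,\chi)\,|X(0)|^{m+1}$.*

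**Theorem 2.** *Let $d\ge1$, $0<\lambda<d$ and $M>M_c$. If $\rho$ is a solution of (1.3) on $[0,T)$ with mass $M$, then*

$$T\le C(d,\lambda,M)\Big(\int|x|^2\rho_0\,dx\Big)^{1+\lambda/2}.$$

The exponents are those dictated by scaling. Neither bound involves the initial energy.

**Corollary.** *Let $d\ge3$ and $\lambda=d-2$. Let $0\le\rho_0\in L^1\cap L^\infty$ satisfy $I(\rho_0)<\infty$ and $\nabla\rho_0^m\in L^2$. The maximal free energy solution of [BCL] is global if and only if $M\le M_c$. If $M>M_c$, then $\|\rho(t)\|_m\to\infty$ in finite time.*

Indeed, by [BCL, Theorem 2.4] this solution either is global or has $\|\rho(t)\|_m\to\infty$ at a finite time, and [BCL] shows that it is global for $M\le M_c$. For other kernels, Theorem 2 bounds the lifespan of every solution in the class above; we do not discuss local existence.

Theorem 2 follows from two functional inequalities.

**Theorem 3.** *Let $\rho$ be admissible with mass $M>0$.*

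*(a) If $M>M_c$, there is $\delta=\delta(d,\lambda,M)>0$ such that for all $\alpha\ge0$*

$$\int\rho\,|v-\alpha x|^2\ge\delta\, I(\rho)^{-\lambda-1}.$$

*(b) There is $B=B(d,\lambda,M)$ such that $F(\rho)\le B\,D(\rho)^{\lambda/(2\lambda+2)}$.*

The constant $\delta$ in (a) is not explicit. Its analogue for particles is.

**Method and credit.** The reduction of blow-up to an inequality like (a) is due to [CG]. To prove (a), we decompose $\rho$ into level sets and test $v$ against two motions of their chords.

The first motion translates each chord according to its midpoint. It is the infinitesimal form of Brock's continuous Steiner symmetrization [Br], which was used in [CHVY] to show that steady states are radial. The second motion dilates each chord at a rate depending on the level. Levels are indexed by mass, as in [DYY].

The rates come from a hidden convexity of $F$ in the variable $(\text{radius})^{-\lambda}$. This is related to the principle that critical points are minimizers, proved in dimension one in [CG, CCH1] and for radial densities with $\lambda\ge d-2$ in [CCH2].

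## 2. A differential inequality

**Lemma 4.** *Let $\lambda,\delta,B>0$. Let $I>0$ and $F$ be locally absolutely continuous on $[0,T)$. Suppose that, almost everywhere, $I'=2\lambda F$, $F'=-D$, and*

$$D\ge\frac{\lambda^2F_+^2}{I}+\delta I^{-\lambda-1},\qquad F\le BD^{\lambda/(2\lambda+2)}.\tag{2.1}$$

*Then $T\le C(\lambda,\delta,B)\,I(0)^{1+\lambda/2}$.*

*Proof.* The hypotheses are preserved on replacing $I(t)$ and $F(t)$ by $R^{-2}I(R^{\lambda+2}t)$ and $R^\lambda F(R^{\lambda+2}t)$. So we may assume $I(0)=1$ and $T>1$.

The function $F$ is decreasing. While it is positive, $F'\le-(F/B)^{2+2/\lambda}$. Hence $F(t)\le Ct^{-\lambda/(\lambda+2)}$ for all $t>0$. This bound is integrable at $0$, so $F(1),I(1)\le C_1$ for some $C_1=C_1(\lambda,B)>0$.

While $F>0$ we also have

$$\frac d{dt}\big(\lambda I^\lambda F^2+\delta\log I\big)=-2\lambda I^\lambda F\Big(D-\frac{\lambda^2F^2}I-\delta I^{-\lambda-1}\Big)\le0 .$$

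Once $F\le0$, the function $I$ is nonincreasing. Thus $I\le I_*:=C_1\exp(\lambda C_1^{\lambda+2}/\delta)$ on $[1,T)$. There $I''=-2\lambda D\le-2\lambda\delta I_*^{-\lambda-1}$, so

$$0<I(1+t)\le C_1+2\lambda C_1t-\lambda\delta I_*^{-\lambda-1}t^2 .$$

This bounds $T$. ∎

## 3. Particles: proof of Theorem 1

We claim that for $\chi>C_N$, $X\in\mathcal R^N$ and $\alpha\ge0$,

$$|\nabla F_N(X)+\alpha X|\ge2^{-\lambda/2}\Big(\frac\chi{C_N}-1\Big)|X|^{-\lambda-1}.\tag{3.1}$$

Let $\ell_k=X_{k+1}-X_k$. Take $V\in\mathcal R^N$ with gaps $a_k$, and let $\kappa$ be its quotient in (1.2). Define $\xi\in\mathbb R^N$ by $\sum\xi_i=0$ and $\xi_{k+1}-\xi_k=\ell_k^{1+\lambda}a_k^{-\lambda}$. For $i<j$, Hölder's inequality gives

$$\xi_j-\xi_i\ge(X_j-X_i)^{1+\lambda}(V_j-V_i)^{-\lambda}.$$

Therefore

$$\nabla F_N(X)\cdot\xi=-\sum_ka_k^{-\lambda}+2\chi\sum_{i<j}\frac{\xi_j-\xi_i}{(X_j-X_i)^{1+\lambda}}\ge(\chi\kappa-1)\sum_ka_k^{-\lambda}.$$

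Since $\ell_k\le\sqrt2|X|$, we have $0\le\xi_j-\xi_i\le\Theta(X_j-X_i)$, where $\Theta=(\sqrt2|X|)^\lambda\sum_ka_k^{-\lambda}$. Vectors with zero sum satisfy $N\,y\cdot z=\sum_{i<j}(y_j-y_i)(z_j-z_i)$. Hence $X\cdot\xi\ge0$ and $|\xi|\le\Theta|X|$. Apply Cauchy–Schwarz to $(\nabla F_N+\alpha X)\cdot\xi$ and let $\kappa\to1/C_N$. This proves (3.1).

Along the flow put $I=|X|^2$, $F=F_N(X)$ and $D=|\nabla F_N|^2$. Then $F'=-D$, and Euler's identity $X\cdot\nabla F_N=-\lambda F$ gives $I'=2\lambda F$. Taking $\alpha=\lambda F_+/I$ in (3.1) gives the first inequality in (2.1), with

$$\delta=2^{-\lambda}(\chi/C_N-1)^2.$$

For the second inequality, set

$$\pi_k=\sum_{i\le k}\partial_iF_N=\ell_k^{-m}-2\chi\sum_{i\le k<j}(X_j-X_i)^{-m}.$$

Then $|\pi_k|\le\sqrt{ND}$, and $\ell_k\le\pi_k^{-1/m}$ whenever $\pi_k>0$. So

$$\lambda F=\sum_k\ell_k\pi_k\le\sum_k(\pi_k)_+^{\lambda/(\lambda+1)}\le N(ND)^{\lambda/(2\lambda+2)}.$$

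Lemma 4 now bounds the maximal existence time $T$. Since $|X|$ stays bounded on $[0,T)$, the smallest gap tends to zero as $t\to T$. ∎

*Remark.* Lemma 4.7(3) of [CG] asserts that, when $\chi=C_p$ with $p<N$, the infimum of $|\nabla F_N|^2-\lambda^2F_N^2$ over $\{|X|=1,\ F_N\ge0\}$ is zero. The proof there only derives consequences of this infimum being zero. By (3.1), it is positive for every $\chi>C_N$.

## 4. Reduction of Theorem 2 to Theorem 3

Let $K_\varepsilon(x)=\lambda^{-1}(|x|^2+\varepsilon^2)^{-\lambda/2}$. For admissible $\rho$,

$$\nabla K_\varepsilon*\rho\to\nabla K*\rho\quad\text{in }L^2(\rho\,dx)\text{ as }\varepsilon\to0.\tag{4.1}$$

If $\lambda<d-1$, this holds because $\nabla K_\varepsilon\to\nabla K$ in $L^1(B_1)$ and uniformly outside the unit ball $B_1$. If $\lambda\ge d-1$, take a smooth cutoff $\zeta$ equal to $1$ near $0$ and write

$$\nabla K_\varepsilon*\rho=(\zeta K_\varepsilon)*\nabla\rho+\nabla((1-\zeta)K_\varepsilon)*\rho .$$

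The first term converges in $L^2$ and the second uniformly.

The same argument bounds the norms in (4.1), uniformly in $\varepsilon$, by $C(M,\|\rho\|_\infty)$, multiplied by $1+\|\nabla\rho\|_2$ in the second case. In particular $\nabla\rho^m/\rho\in L^2(\rho\,dx)$.

Integrating by parts, symmetrizing the term containing $K_\varepsilon$, and letting $\varepsilon\to0$ gives the virial identity

$$\int\rho\,v\cdot x=d\int\rho^m-\frac\lambda2\int\rho\,K*\rho=\lambda F(\rho).\tag{4.2}$$

A solution satisfies $\partial_t\rho+\operatorname{div}(\rho v)=0$, with $v\in L^2(\rho\,dx\,dt)$ locally in time. The usual cutoff argument shows that mass is conserved, that $I$ stays finite, and that $I'=2\int\rho\,v\cdot x$. So $\rho(t)$ is admissible for almost every $t$, and $I'=2\lambda F$.

By the bounds above, $\nabla\rho^m/\rho$ also lies in $L^2(\rho\,dx\,dt)$ locally in time. Under these two integrability conditions, the Wasserstein chain rule states that $q^{-1}\int\rho^m$ is locally absolutely continuous with derivative $\int\nabla\rho^m\cdot v$ [AGS, Corollary 2.4.10, Theorems 8.3.1 and 10.4.6, §10.1.2]. Moreover,

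$$\frac d{dt}\,\frac12\int\rho\,K_\varepsilon*\rho=\int\rho\,v\cdot\nabla K_\varepsilon*\rho .$$

We integrate this in time and let $\varepsilon\to0$, using (4.1) and dominated convergence. Together these identities give $F'=-D$.

By (4.2), Theorem 3(a) with $\alpha=\lambda F_+/I$ is the first inequality in (2.1). Theorem 3(b) is the second. So Theorem 2 follows from Theorem 3 and Lemma 4. The rest of the paper proves Theorem 3.

## 5. The interaction of two concentric balls

From now on, $e$ is uniformly distributed on $\mathbb S^{d-1}$, and $Z,Z'$ are uniformly distributed in $B_1$. These variables are independent. Define

$$U_t(x)=\mathbb E\,K(x-tZ'),\qquad J(r,r')=\mathbb E\,K(rZ-r'Z'),$$

$$\gamma(t)=d\,\mathbb E\,[U_t(Z)-U_t(e)]\qquad(t\ge0).$$

For $t>0$, the function $U_t=t^{-\lambda}U_1(\cdot/t)$ is bounded, continuous and radially nonincreasing. Also $\mathbb E\,U_t(Z)=\mathbb E\,U_1(tZ')$. It follows that $\gamma$ is continuous and nonnegative on $[0,\infty)$ and tends to $0$ at infinity. Differentiating the average of $U_{r'}$ over $B_r$ gives

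$$\partial_rJ(r,r')=-r^{-\lambda-1}\gamma(r'/r).\tag{5.1}$$

Since $J$ is symmetric, it is $C^1$ on $(0,\infty)^2$.

**Lemma 5.** *For all $a,a',r,r'>0$,*

$$\lambda J(a,a')\le a^{-\lambda}\gamma(r'/r)+(a')^{-\lambda}\gamma(r/r').$$

*Proof.* We first show that $\gamma$ is nonincreasing on $(0,1)$. There $\gamma(t)=\mathbb E\,V(tZ')$, where $V(y)=d\,(U_1(y)-\mathbb E\,K(e-y))$. It suffices to show that $V$ is radially nonincreasing in $B_1$. Away from the origin, $\Delta K=(\lambda+2-d)|x|^{-\lambda-2}$.

If $\lambda\ge d-2$, then $y\mapsto\mathbb E\,K(e-y)$ is radial and subharmonic in $B_1$. It is therefore radially nondecreasing, and the claim follows.

If $\lambda<d-2$, the divergence theorem and an integration by parts give

$$V(y)=-\mathbb E\,[Z\cdot\nabla K(Z-y)]=\frac{d-2-\lambda}{2|B_1|}\int(1-|x|^2)_+\,|x-y|^{-\lambda-2}\,dx .$$

A convolution of nonnegative radially nonincreasing functions is radially nonincreasing, so the claim follows again.

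Now put $\hat J(u,u')=J(u^{-1/\lambda},(u')^{-1/\lambda})$. This function is symmetric and homogeneous of degree one. By (5.1),

$$\lambda\,\partial_u\hat J(u,u')=\gamma\big((u/u')^{1/\lambda}\big).$$

Thus $j(u)=\hat J(u,1)$ is concave on $(0,1)$. Since $j(u)=uj(1/u)$, it is also concave on $(1,\infty)$. Being $C^1$, it is concave on $(0,\infty)$. Hence $\hat J(u,u')=u'j(u/u')$ is concave.

By homogeneity, the tangent planes of $\hat J$ pass through the origin. The asserted inequality says that $\hat J(a^{-\lambda},(a')^{-\lambda})$ lies below the tangent plane at $(r^{-\lambda},(r')^{-\lambda})$. ∎

## 6. The interaction of two general sets

Call a Borel set $E$ *regular* if $0<|E|<\infty$ and, in every direction, almost every line meets $E$ in a relatively open set. Its *radius* $r$ is defined by $|B_r|=|E|$.

Let $X$ be uniform in $E$ and independent of $e$. Its *chord* $\Gamma$ is the component of $E\cap(X+\mathbb Re)$ containing $X$. Almost surely this is a bounded open segment. Let $\ell$ be its length, and let $c$ be the scalar product of its midpoint with $e$. These quantities are measurable, because projections of Borel sets are Lebesgue measurable.

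By Fubini's theorem, given $e$ and $\Gamma$, the point $X$ is uniform on $\Gamma$. In particular,

$$c=\mathbb E\,[X\cdot e\mid e,\Gamma],\qquad\mathbb E\,(X\cdot e-c)^2=\tfrac1{12}\mathbb E\,\ell^2.\tag{6.1}$$

Let $b$ be the distance from $X$ to the forward endpoint of $\Gamma$. Given $e$ and $\Gamma$, both $b$ and $2|X\cdot e-c|$ are uniform on $(0,\ell)$.

**Lemma 6.** *With $\phi(s)=1-\exp(-s)$, we have*

$$\mathbb E\,\ell^2\le4r^2,\qquad\mathbb E\,\phi(2|X\cdot e-c|)\le\mathbb E\,\phi(2r|Z\cdot e|).$$

*Proof.* If $d=1$, then $\ell\le2r$. If $d\ge2$, polar coordinates about $X$ give $\mathbb E\,b^d\le r^d$. So $\mathbb E\,\ell^2=3\,\mathbb E\,b^2\le3r^2$.

Next,

$$\mathbb E\,\phi(b)\le\mathbb E\int_0^\infty\exp(-s)\,1_E(X+se)\,ds=\frac1{|\mathbb S^{d-1}||E|}\iint_{E\times E}\frac{\exp(-|x-y|)}{|x-y|^{d-1}}\,dx\,dy,$$

with equality when $E$ is a ball. By Riesz's rearrangement inequality [LL, Theorem 3.7], the right side is at most its value for $B_r$. ∎

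Let $E'$ be a second regular set, of radius $r'$. Let $Y$ be uniform in $E'$ and independent of $(X,e)$. Define $\Gamma',\ell',c'$ using the same direction $e$. Put $w=\operatorname{diam}(\Gamma\cup\Gamma')$ and $f_\varepsilon=-\partial_eK_\varepsilon(X-Y)$, and define

$$P_\varepsilon(E,E')=\mathbb E\,[(X\cdot e-c')f_\varepsilon],\qquad S_\varepsilon(E,E')=\mathbb E\,[(c-c')f_\varepsilon],$$

$$\sigma(E,E')=\mathbb E\,\frac{(c-c')^2}{w^2}.$$

The first two integrands are bounded by $C_\varepsilon(1+\ell+\ell')$, and the third by $1$. The quantity $S_\varepsilon$ is symmetric in $E$ and $E'$.

**Lemma 7.** *The quantities $P_\varepsilon$ and $S_\varepsilon$ are nonnegative. As $\varepsilon\downarrow0$ they increase to limits $P,S\in[0,\infty]$, and*

$$\mathbb E\,\frac{(c-c')^2}{w^{\lambda+2}}\le S(E,E')\le P(E,E')+P(E',E).\tag{6.2}$$

*Proof.* Condition on $e,\Gamma,\Gamma'$. Let $L$ be Lipschitz and radially nonincreasing. Let $x_s$ be the point on the line of $\Gamma$ with $x_s\cdot e=s$, and let $u(s)$ be the average of $L(x_s-y)$ over $y\in\Gamma'$. Then $u$ is symmetric about $c'$ and nonincreasing in $|s-c'|$.

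With $f=-\partial_eL(X-Y)$, the conditional expectations of $(X\cdot e-c')f$ and $(c-c')f$ are, respectively,

$$-\frac1\ell\int_{c-\ell/2}^{c+\ell/2}(s-c')u'(s)\,ds\ge0,\qquad\frac{c-c'}\ell\Big(u\big(c-\tfrac\ell2\big)-u\big(c+\tfrac\ell2\big)\Big)\ge0 .$$

Taking $L=K_\varepsilon$ gives nonnegativity. Taking $L=K_\varepsilon-K_{\varepsilon'}$ with $\varepsilon<\varepsilon'$ gives monotonicity.

The function $L=K_\varepsilon+\frac12(w^2+\varepsilon^2)^{-\lambda/2-1}\min(|x|,w)^2$ is also radially nonincreasing. Using it, we get

$$\mathbb E\,[(c-c')f_\varepsilon\mid e,\Gamma,\Gamma']\ge(c-c')^2(w^2+\varepsilon^2)^{-\lambda/2-1}.$$

This proves the lower bound in (6.2). The upper bound follows from

$$P_\varepsilon(E,E')+P_\varepsilon(E',E)-S_\varepsilon(E,E')=\mathbb E\,[((X-Y)\cdot e)f_\varepsilon]\ge0.\qquad∎$$

The next lemma compares an arbitrary pair of sets with two concentric balls. It is invariant under dilations and uniform in $r'/r$. This lets us treat densities that concentrate at many different scales.

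**Lemma 8.** *For every $\tau>0$ there is $A=A(d,\lambda,\tau)$ such that all regular sets $E,E'$ satisfy*

$$\gamma(r'/r)\le d\,r^\lambda P(E,E')+\tau+A\,\sigma(E,E').$$

*Proof.* Suppose that the inequality fails with $A=n$ for a pair $(E_n,E_n')$, for every $n$. We omit the index $n$ where possible.

By scaling we may take $r=1$. Since $\gamma$ is bounded, $\sigma\to0$. Since $\gamma(r')>\tau$, the radii $r'$ are bounded. Passing to a subsequence, $r'\to t\in[0,\infty)$ and

$$\limsup_n d\,P(E_n,E_n')\le\gamma(t)-\tau.\tag{6.3}$$

*Step 1: tightness.* By Lemma 6, $\ell$ and $\ell'$ are bounded in $L^2$. The variable $\kappa=|c-c'|/w\in[0,1]$ tends to $0$ in probability. Let $\beta=|(X-Y)\cdot e|/|X-Y|$. Its law does not depend on $n$ and has no atom at $0$. From

$$|(X-Y)\cdot e|\le|c-c'|+\ell+\ell',\qquad w\le|X-Y|+\ell+\ell',$$

we get $(\beta-\kappa)|X-Y|\le2(\ell+\ell')$. Thus $X-Y$ is tight. Hence $w$ is tight, and $c-c'\to0$ in probability.

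By independence, there are a fixed $R$ and points $y_n$ with $\mathbb P(|X-y_n|\le R)\ge\frac12$. Translate both sets so that $y_n=0$. Then

$$\mathbb P(|Y|>R+R')\le2\,\mathbb P(|X-Y|>R').$$

So $Y$ is tight, and therefore $X$ is tight. Along a subsequence, $(X,Y)$ converges in law to an independent pair $(X_\infty,Y_\infty)$.

*Step 2: a common centre.* The function

$$y\mapsto\mathbb E\Big[\sqrt{1+|X_\infty-y|^2}-|X_\infty|\Big]$$

is strictly convex and coercive. After a fixed translation, its unique minimizer is $0$. A reflection that preserves the law of $X_\infty$ changes this function by at most an additive constant, so it fixes $0$.

Pass to a subsequence such that, for almost every fixed $e$, we have $c-c'\to0$ in probability. Fix such an $e$. Then $c$ and $c'$ are independent. Hence $c-z_n\to0$ and $c'-z_n\to0$ in probability, where $z_n$ is a median of $c'$.

The point $X^*=X-2(X\cdot e-c)e$ has the same law as $X$. So $2c=(X+X^*)\cdot e$ is tight, and $(z_n)$ is bounded. If $z$ is a limit point of $(z_n)$, then reflection in $\{x\cdot e=z\}$ preserves the law of $X_\infty$. Thus $z=0$.

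Integrating over $e$, we conclude that $c\to0$ and $c'\to0$ in probability.

*Step 3: the limits are balls.* The function $\psi(x)=\mathbb E\,\phi(2|x\cdot e|)$ is bounded, continuous, radial and strictly increasing in $|x|$. Lemma 6 and Step 2 give

$$\mathbb E\,\psi(X_\infty)\le\mathbb E\,\psi(Z),\qquad\mathbb E\,\psi(Y_\infty)\le\mathbb E\,\psi(tZ').$$

The law of $X_\infty$ has density at most $1/|B_1|$. Among such laws, the uniform law on $B_1$ is the unique minimizer of $\mathbb E\,\psi$. So $X_\infty$ has the law of $Z$. If $t>0$, the same argument shows that $Y_\infty$ has the law of $tZ'$. If $t=0$, the second inequality gives $Y_\infty=0$ directly.

*Step 4: conclusion.* Fix $\varepsilon>0$. The integrand of $P_\varepsilon$ is bounded in $L^2$, and it converges in law by Steps 2 and 3. Using $\mathbb E\,[e\otimes e]=\mathrm{Id}/d$ and the divergence theorem, we obtain

$$d\,P_\varepsilon(E_n,E'_n)\to-\mathbb E\,[Z\cdot\nabla K_\varepsilon(Z-tZ')]=d\,\mathbb E\,[K_\varepsilon(Z-tZ')-K_\varepsilon(e-tZ')].$$

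As $\varepsilon\to0$, the right side tends to $\gamma(t)$, by monotone convergence in each term. Since $P\ge P_\varepsilon$, this contradicts (6.3). ∎

## 7. Proof of Theorem 3

### 7.1. Decomposition into level sets

Let $\rho$ be admissible with mass $M$. We use the precise representative of $\rho^m\in H^1$. In each direction, it is locally absolutely continuous on almost every line [EG, §4.9].

For $0<\mu<M$, define $h(\mu)>0$ by $\int(\rho-h(\mu))_+=\mu$. The set $E_\mu=\{\rho>h(\mu)\}$ is regular, and its radius $r(\mu)$ is nondecreasing in $\mu$. The change of variables $d\mu=-|\{\rho>h\}|\,dh$ gives

$$\rho=\int_0^M\frac{1_{E_\mu}}{|E_\mu|}\,d\mu,\qquad h(\mu)=\int_\mu^M\frac{d\nu}{|E_\nu|},\qquad\int\rho^m=m\int_0^Mh(\mu)^q\,d\mu.\tag{7.1}$$

These formulas hold for every bounded integrable density.

Write $\mathbb E_\mu$ for expectation with $X$ uniform in $E_\mu$. Set

$$P_{\mu\nu}=P(E_\mu,E_\nu),\qquad S_{\mu\nu}=S(E_\mu,E_\nu),\qquad\bar S=\iint S_{\mu\nu}\,d\mu\,d\nu .$$

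Integrals in $\mu$ and $\nu$ are over $(0,M)$ unless stated otherwise. For vector fields $\xi,\xi'\in L^2(\rho\,dx)$, (7.1) gives

$$\int\mathbb E_\mu[(\xi(X)\cdot e)(\xi'(X)\cdot e)]\,d\mu=\frac1d\int\rho\,\xi\cdot\xi'.\tag{7.2}$$

In particular, by (6.1),

$$\int\mathbb E_\mu c^2\,d\mu+\int\mathbb E_\mu(X\cdot e-c)^2\,d\mu=\frac{I(\rho)}d.\tag{7.3}$$

Let $\Pi(s)=\frac mq s^q$. For bounded measurable $\theta\ge0$ on $(0,M)$, define

$$Q(\theta)=\int\theta(\mu)\,\mathbb E_\mu\big[\Pi(\rho(X))-\Pi(h(\mu))\big]\,d\mu .$$

The same change of variables gives $\int(\Pi(\rho)-\Pi(h(\mu)))_+\,dx=m\int_0^\mu h(\nu)^{q-1}d\nu$. Hence

$$Q(\theta)=m\int_0^Mh(\nu)^{q-1}\int_\nu^M\frac{\theta(\mu)}{|E_\mu|}\,d\mu\,d\nu.\tag{7.4}$$

**Lemma 9.** *The functions $S_{\mu\nu}$ and $P_{\mu\nu}$ are integrable on $(0,M)^2$, and*

$$\int\mathbb E_\mu[c\;v(X)\cdot e]\,d\mu=-\tfrac12\bar S,\tag{7.5}$$

$$\int\theta(\mu)\,\mathbb E_\mu[(X\cdot e-c)\,v(X)\cdot e]\,d\mu=Q(\theta)+\iint\theta(\mu)(S_{\mu\nu}-P_{\mu\nu})\,d\mu\,d\nu.\tag{7.6}$$

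*Proof.* Both terms of $v$ lie in $L^2(\rho\,dx)$. By (7.2) and (7.3), we may treat them separately.

On almost every chord of $E_\mu$, the function $\Pi(\rho)$ is absolutely continuous, with derivative $\partial_e\rho^m/\rho$. It equals $\Pi(h(\mu))$ at both endpoints. With $s=x\cdot e$, it follows that

$$\int_\Gamma\partial_e\Pi(\rho)\,ds=0,\qquad-\int_\Gamma(s-c)\,\partial_e\Pi(\rho)\,ds=\int_\Gamma\big(\Pi(\rho)-\Pi(h(\mu))\big)\,ds.$$

So the diffusion term contributes $0$ to (7.5) and $Q(\theta)$ to (7.6).

For the interaction term, first replace $K$ by $K_\varepsilon$ and expand $\rho$ using (7.1). Let $X$ be uniform in $E_\mu$ and $Y$ uniform in $E_\nu$. Since $f_\varepsilon$ changes sign when $X$ and $Y$ are exchanged, the contribution to (7.5) is

$$-\iint\mathbb E\,[cf_\varepsilon]\,d\mu\,d\nu=-\frac12\iint S_\varepsilon(E_\mu,E_\nu)\,d\mu\,d\nu .$$

Since $X\cdot e-c=(X\cdot e-c')-(c-c')$, the contribution to (7.6) is

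$$\iint\theta(\mu)(S_\varepsilon-P_\varepsilon)(E_\mu,E_\nu)\,d\mu\,d\nu .$$

Now let $\varepsilon\to0$, using (4.1) and monotone convergence. The first identity yields $\bar S<\infty$ and (7.5). The second yields (7.6) and, with $\theta=1$, the integrability of $P_{\mu\nu}$. ∎

### 7.2. Proof of (a)

A mass-preserving dilation reduces the claim to the case $I(\rho)=1$. Put $\eta=\|v-\alpha x\|_{L^2(\rho\,dx)}$. We must bound $\eta$ from below.

*Step 1: a comparison density.* Since $M>M_c$, there is a density $g$ of mass $M'<M$ with $F(g)<0$. By Riesz's inequality we may take $g$ radially nonincreasing. Replacing $g$ by $\min(g,H)$, with $H<\operatorname{ess\,sup}g$ large enough, we may also assume that $g$ is bounded and equal to its maximum on a ball $B_{a_0}$. We still denote its mass by $M'$.

Fix this $g$. It depends only on $d,\lambda,M$. For $0<\mu<M'$, let $h_g(\mu)$ and $a(\mu)\ge a_0$ be its heights and radii in the decomposition (7.1). Choose

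$$\theta(\mu)=\Big(\frac{r(\mu)}{a(\mu)}\Big)^\lambda\quad(\mu<M'),\qquad\theta(\mu)=0\quad(\mu\ge M').$$

Among sets of a given volume, the centred ball minimizes the second moment. Hence

$$1=\int\mathbb E_\mu|X|^2\,d\mu\ge\frac d{d+2}(M-M')\,r(M')^2 .$$

Therefore $\theta\le\Theta$ for a constant $\Theta=\Theta(d,\lambda,M)$.

*Step 2: comparison of energies.* For $\mu<M'$ we have $\theta(\mu)^{1/q}=|E_\mu|/|B_{a(\mu)}|$. For $\nu<M'$, Hölder's inequality and (7.1) give

$$\int_\nu^M\frac{\theta(\mu)}{|E_\mu|}\,d\mu\le\Big(\int_\nu^{M'}\frac{d\mu}{|B_{a(\mu)}|}\Big)^q\Big(\int_\nu^M\frac{d\mu}{|E_\mu|}\Big)^{1-q}=h_g(\nu)^q\,h(\nu)^{1-q}.$$

By (7.4) and (7.1), $Q(\theta)\le\int g^m$.

On the other hand, Lemma 5 and symmetry in $\mu,\nu$ give

$$\iint_{(0,M')^2}a(\mu)^{-\lambda}\gamma\Big(\frac{r(\nu)}{r(\mu)}\Big)\ge\frac\lambda2\iint_{(0,M')^2}J(a(\mu),a(\nu))=\frac\lambda2\int g\,K*g .$$

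The last expression equals $d\int g^m+\lambda|F(g)|$. Applying Lemma 8 to the left side, we obtain, for every $\tau>0$,

$$\lambda|F(g)|\le d\Big(\iint\theta(\mu)P_{\mu\nu}-Q(\theta)\Big)+a_0^{-\lambda}\Big(\tau M^2+A\iint\sigma(E_\mu,E_\nu)\Big).\tag{7.7}$$

*Step 3: estimates in terms of $\eta$.* By (6.1),

$$\mathbb E_\mu[c\,X\cdot e]=\mathbb E_\mu c^2\ge0,\qquad\mathbb E_\mu[(X\cdot e-c)\,X\cdot e]=\mathbb E_\mu(X\cdot e-c)^2\ge0.$$

Write $v=(v-\alpha x)+\alpha x$ and recall that $\alpha\ge0$. By (7.2), (7.3) and Cauchy–Schwarz, the left side of (7.5) is at least $-\eta/d$, and the left side of (7.6) is at least $-\Theta\eta/d$. Consequently

$$\bar S\le\frac{2\eta}d,\qquad\iint\theta(\mu)P_{\mu\nu}-Q(\theta)\le\frac{3\Theta\eta}d.\tag{7.8}$$

Let $R>0$. Distinguishing the cases $w\le R$ and $w>R$, and using (6.2), we get

$$\sigma(E_\mu,E_\nu)\le R^\lambda S_{\mu\nu}+R^{-2}\,\mathbb E\,w^2 .$$

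We have $w\le|X|+|Y|+\ell+\ell'$, and (6.1) gives $\mathbb E\,\ell^2\le12\,\mathbb E|X|^2$. Thus $\mathbb E\,w^2\le52(\mathbb E|X|^2+\mathbb E|Y|^2)$. Since $I(\rho)=1$,

$$\iint\sigma(E_\mu,E_\nu)\le2R^\lambda\eta+104MR^{-2}.\tag{7.9}$$

*Step 4: conclusion.* Inserting (7.8) and (7.9) into (7.7) gives

$$\lambda|F(g)|\le\big(3\Theta+2Aa_0^{-\lambda}R^\lambda\big)\eta+a_0^{-\lambda}\big(\tau M^2+104AMR^{-2}\big).$$

Choose first $\tau$, which fixes $A$, and then $R$, so that the last term is at most $\lambda|F(g)|/2$. These choices depend only on $d,\lambda,M$. So $\eta$ is bounded below by a positive constant depending only on $d,\lambda,M$. ∎

### 7.3. Proof of (b)

Let $H>0$, $\Lambda=\{\mu:h(\mu)\le H\}$ and $\theta=1_\Lambda$. By (4.2) and (7.2),

$$qF(\rho)=\int\mathbb E_\mu[(X\cdot e)(v(X)\cdot e)]\,d\mu .$$

Decompose $X\cdot e=c+\theta\,(X\cdot e-c)+(1-\theta)(X\cdot e-c)$. Lemma 9 gives

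$$qF(\rho)=\Big[\iint_{\Lambda\times(0,M)}(S_{\mu\nu}-P_{\mu\nu})-\frac{\bar S}2\Big]+Q(\theta)+\int_{\Lambda^c}\mathbb E_\mu[(X\cdot e-c)\,v(X)\cdot e]\,d\mu .$$

The bracket is nonpositive. Indeed, by (6.2), the symmetry of $S$, and $P,S\ge0$,

$$\iint_{\Lambda\times(0,M)}(S_{\mu\nu}-P_{\mu\nu})\le\frac12\iint_{\Lambda\times\Lambda}S_{\mu\nu}+\iint_{\Lambda\times\Lambda^c}S_{\mu\nu}\le\frac{\bar S}2 .$$

Next,

$$Q(\theta)=\int_0^H\!\!\int(\Pi(\rho)-\Pi(h))_+\,dx\,dh\le\frac mq\int\rho^q\min(\rho,H)\le\frac mqMH^q .$$

Finally, for $\mu\notin\Lambda$ we have $|E_\mu|\le M/H$. By (6.1) and Lemma 6,

$$\mathbb E_\mu(X\cdot e-c)^2\le\frac{r(\mu)^2}3\le CH^{-2/d}.$$

Cauchy–Schwarz and (7.2) now give

$$F(\rho)\le C(d,\lambda,M)\big(H^{\lambda/d}+H^{-1/d}D(\rho)^{1/2}\big).$$

Take $H=D(\rho)^{d/(2\lambda+2)}$, or let $H\to0$ if $D(\rho)=0$. This proves (b), and completes the proofs of Theorems 3 and 2. ∎

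## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[BCL] A. Blanchet, J. A. Carrillo, P. Laurençot, *Critical mass for a Patlak–Keller–Segel model with degenerate diffusion in higher dimensions*, Calc. Var. PDE 35 (2009); arXiv:0801.2310.

[BK] J. Bedrossian, I. C. Kim, *Global existence and finite time blow-up for critical Patlak–Keller–Segel models with inhomogeneous diffusion*, SIAM J. Math. Anal. 45 (2013); arXiv:1108.5301.

[Br] F. Brock, *Continuous Steiner-symmetrization*, Math. Nachr. 172 (1995).

[CCH1] V. Calvez, J. A. Carrillo, F. Hoffmann, *The geometry of diffusing and self-attracting particles in a one-dimensional fair-competition regime*, arXiv:1612.08225.

[CCH2] V. Calvez, J. A. Carrillo, F. Hoffmann, *Uniqueness of stationary states for singular Keller–Segel type models*, arXiv:1905.07788.

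[CCY] J. A. Carrillo, K. Craig, Y. Yao, *Aggregation-diffusion equations: dynamics, asymptotics, and singular limits*, arXiv:1810.03634.

[CG] V. Calvez, T. O. Gallouët, *Blow-up phenomena for gradient flows of discrete homogeneous functionals*, arXiv:1603.05380.

[CHVY] J. A. Carrillo, S. Hittmeir, B. Volzone, Y. Yao, *Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics*, Invent. Math. 218 (2019); arXiv:1603.07767.

[DYY] M. G. Delgadino, X. Yan, Y. Yao, *Uniqueness and nonuniqueness of steady states of aggregation-diffusion equations*, Comm. Pure Appl. Math. 75 (2022).

[EG] L. C. Evans, R. F. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[LL] E. H. Lieb, M. Loss, *Analysis*, 2nd ed., AMS, 2001.

[Y] Y. Yao, *Asymptotic behavior for critical Patlak–Keller–Segel model and a repulsive-attractive aggregation equation*, arXiv:1112.4617.
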